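\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=black,citecolor=black]{hyperref}

\newtheorem{thrm}{Theorem}[section]
\newtheorem{lem}[thrm]{Lemma}
\newtheorem{prop}[thrm]{Proposition}
\newtheorem{conj}[thrm]{Conjecture}
\newtheorem{thrmx}{Theorem}
\renewcommand{\thethrmx}{\Alph{thrmx}}
\newtheorem{corx}[thrmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thrm]{Definition}
\newtheorem{exmple}[thrm]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\nd}{nd}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\KK}{\mathfrak{K}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Veff}{V_{\LL,\mathrm{eff}}}
\newcommand{\Vdeg}{V_{\LL,\mathrm{deg}}}
\newcommand{\Vmov}{V_{\LL,\mathrm{mov}}}
\newcommand{\Vneg}{V_{\LL,\mathrm{neg}}}

\title[Hard Lefschetz classes of dimension two]{Hard Lefschetz classes of dimension two: arbitrary nef collections on K\"ahler manifolds, and supercritical collections in any characteristic}
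\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the kernel on $H^{1,1}$ of the product of any $n-2$ nef classes on a compact K\"ahler manifold of dimension $n$, and with it the equality cases of the Khovanskii--Teissier inequality. Neither projectivity nor any bound on numerical dimensions is assumed. For a critical collection, the kernel is spanned by the prime divisors that it contains and by differences of degenerate pairs of movable classes. For the other collections, approximately degenerate pairs are needed as well. This is a corrected form of the conjecture of Hu and Xiao on arbitrary collections. We also prove their conjecture on supercritical collections over algebraically closed fields of any characteristic.

The key ingredients are a quantitative local Hodge index inequality and an inequality between the inverses of mixed and unmixed Lefschetz operators.
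\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Let $X$ be a compact K\"ahler manifold of dimension $n\geq 3$, and put $m=n-2$. If $L_1,\dots,L_m$ are K\"ahler classes, their product $\LL=L_1\cdots L_m$ defines an isomorphism
\[
\LL: H^{1,1}(X,\R)\longrightarrow H^{n-1,n-1}(X,\R).
\]
If the $L_i$ are only nef, this map may have a kernel, written $\ker\LL$. Following Hu and Xiao \cite{HX1}, we call $\LL$ a \emph{hard Lefschetz class} when $\ker \LL=0$.

The kernel governs equality in the Khovanskii--Teissier inequality
\begin{equation}\label{KT}
(\LL\cdot A\cdot B)^2\geq (\LL\cdot A^2)(\LL\cdot B^2)
\end{equation}
for nef classes $A,B$. The convex counterpart of \eqref{KT} is the Alexandrov--Fenchel inequality. Shenfeld and van Handel \cite{SvH23} found its extremals for polytopes and asked for an algebraic analogue. For general convex bodies, see the recent preprint \cite{XZ}.

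\subsection{The conjectures and earlier work}
The symbol $\LL$ also denotes the collection $(L_1,\dots,L_m)$. For $I\subset[m]=\{1,\dots,m\}$, put $L_I=\sum_{i\in I}L_i$ and $\LL_I=\prod_{i\in I}L_i$. The numerical dimension of a nef class is $\nd(L)=\max\{k:L^k\neq0\}$. The collection is \emph{subcritical}, \emph{critical} or \emph{supercritical} if, for all nonempty $I$, the number $\nd(L_I)-|I|$ is at least $0$, $1$ or $2$ respectively.

Call a prime divisor $D$ \emph{null} if $\LL\cdot D=0$, and let $\Veff$ be the span of the null divisors. Fix a K\"ahler class $\omega$. A pair of classes $(P,P')$ is \emph{$\LL$-degenerate} if
\begin{equation}\label{degenerate}
\LL\cdot P\cdot P'=0,\qquad \LL\cdot\omega\cdot P=\LL\cdot\omega\cdot P'.
\end{equation}
Let $\Vdeg$ be the span of the classes $\mu_*(\alpha-\beta)$, where $\mu$ is a K\"ahler modification of $X$ and $(\alpha,\beta)$ is a $\mu^*\LL$-degenerate pair of nef classes. Hu and Xiao formulated the question of Shenfeld and van Handel as follows \cite[\S1.2]{HX1}.

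\begin{conj}\label{conj alg}
On a smooth projective variety over an algebraically closed field, the kernel on $N^1(X)$ of a supercritical collection of nef classes is $\Veff$.
\end{conj}

\begin{conj}\label{conj an}
On a compact K\"ahler manifold, $\ker\LL=\Veff+\Vdeg$ for every collection of nef classes.
\end{conj}

The main theorem of \cite{HX1} proves Conjecture \ref{conj alg} in characteristic zero when $\nd(L_k)\geq k+2$ for all $k$. In the K\"ahler setting, that paper treats big and nef collections, certain smooth fibrations, and tori, the last by means of Panov's theorem \cite{Pan}. Supercritical collections of free classes are treated in \cite{HX2}.

The strongest earlier result is due to Hu \cite[Theorem 1.10]{Hu}, who proved $\ker\LL=\Veff$ for all supercritical collections on complex projective manifolds. He uses degenerations of Hodge structures to reduce to powers of one class, and then applies \cite{HX1}, which relies on hyperplane sections.

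\subsection{The main results}
Recall that a class is \emph{movable} if it is a limit of push-forwards of K\"ahler classes from modifications.

\begin{defn}
Let $\Vmov$ be the span of the differences $P-P'$ of $\LL$-degenerate pairs of movable classes on $X$. A class $\gamma$ is \emph{negligible} if for every $\delta>0$ there are movable classes $P,P'$ with
\[
\gamma-(P-P')\in\Veff,\qquad \LL\cdot\omega\cdot(P+P')<\delta.
\]
The negligible classes form a vector space $\Vneg$ containing $\Veff$.
\end{defn}

The pairs in the second part of the definition satisfy \eqref{degenerate} up to an error $O(\delta)$, by Lemma \ref{lorentz}(3).

\begin{thrmx}\label{A}
Let $\LL$ be any collection of $n-2$ nef classes on a compact K\"ahler manifold of dimension $n\geq3$. Then
\[
\ker\LL=\Vneg+\Vmov.
\]
If $\LL\neq0$, the following refinements hold.
\begin{enumerate}
\item It suffices to use degenerate pairs $(P,bL_I)$, where $\nd(L_I)\leq|I|+1$, the class $P$ is movable, and $L_I-P$ is pseudo-effective.
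\item Let $M$ be the union of the sets $I$ with $\nd(L_I)=|I|$. Then
\[
\Vneg=\Veff+\ker\big(\LL_M\cdot\omega^{m-|M|}\big).
\]
\end{enumerate}
In particular, $\ker\LL=\Veff+\Vmov$ for every critical collection.
\end{thrmx}

Theorem \ref{A} differs from Conjecture \ref{conj an} in two ways. Movable classes replace nef classes on a single modification, and $\Vneg$ replaces $\Veff$ for non-critical collections. The second change is necessary: Example \ref{example} shows that the conjecture fails as stated. We do not know whether the first change is necessary for critical collections.

\begin{corx}\label{B}
In the setting of Theorem \ref{A}, $\LL$ is a hard Lefschetz class if and only if the following hold:
\begin{enumerate}
\item the collection is critical;
\item no prime divisor is null;
\item whenever $\nd(L_I)=|I|+1$, every movable class $P$ with $L_I-P$ pseudo-effective is a multiple of $L_I$.
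\end{enumerate}
Moreover, nef classes $A,B$ with $\LL\cdot A\cdot B>0$ give equality in \eqref{KT} if and only if $A-cB\in\Veff+\Vmov+\ker(\LL_M\cdot\omega^{m-|M|})$ for some $c>0$.
\end{corx}

Our second theorem removes both extra hypotheses from the main theorem of \cite{HX1}. Its proof uses no Lefschetz hyperplane theorem, and no Hodge theory beyond the Hodge index theorem.

\begin{thrmx}\label{C}
Conjecture \ref{conj alg} holds in every characteristic.
\end{thrmx}

To prove Theorem \ref{A}, we replace $L_i$ by $L_i+\ep\omega$ and estimate the inverse Lefschetz operator as $\ep\to0$. For K\"ahler classes $A_1,\dots,A_m$ and $C\in H^{n-1,n-1}(X,\R)$, put
\[
q(C;A_1,\dots,A_m)=C\cdot x,\qquad\text{where } A_1\cdots A_m\cdot x=C.
\]
We write $q(C;\alpha)$ when all $A_i$ equal $\alpha$. The following inequality reduces the problem to that case. When $h^{1,1}=1$ it is an identity, namely Feynman's parametrization of the inverse of a product.

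\begin{thrmx}\label{D}
Let $dt$ be the uniform probability measure on the simplex $\Delta=\{t\in\R^m_{\geq0}:\sum t_i=1\}$. Then
\[
q(C;A_1,\dots,A_m)\geq\int_\Delta q(C;t_1A_1+\dots+t_mA_m)\,dt.
\]
\end{thrmx}

The integrand is estimated in Theorem \ref{unmixed}, which takes the place of hyperplane sections. That estimate uses the differentiability of the volume on K\"ahler manifolds, proved in a recent preprint of Tosatti \cite{Tos}. Theorems \ref{C} and \ref{D} do not depend on \cite{Tos}.

\subsection*{Organization}
Section \ref{sec prel} recalls Lorentzian forms and positivity, and Section \ref{sec collec} contains elementary facts on nef collections. In Section \ref{sec local} we prove the local Hodge index inequality and the estimates for $q$. Section \ref{sec char} contains the proofs of Theorems \ref{C} and \ref{A} and of Corollary \ref{B}. Section \ref{sec ex} gives an example and two open questions.

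\section{Preliminaries}\label{sec prel}

The space $X$ is either a compact K\"ahler manifold, with $V=H^{1,1}(X,\R)$, or a smooth projective variety, with $V=N^1(X)$. In the second case ``K\"ahler'' means ``ample''. We identify divisors with their classes and often omit the dots in products.

A \emph{curve class} is a linear form on $V$. We write $x\leq y$ if $y-x$ is pseudo-effective. For curve classes, $C\leq C'$ means that $CT\leq C'T$ for all pseudo-effective $T$. Note that a pseudo-effective class $T$ satisfies $\LL T=0$ if and only if $\LL\omega T=0$.

\subsection{Lorentzian forms}
A symmetric bilinear form is \emph{Lorentzian} if it has at most one positive eigenvalue. We regard a product of $n-2$ classes as a bilinear form on $V$.

By the Hodge index theorem, a product of nef classes is Lorentzian. This holds on compact K\"ahler manifolds \cite{DN} and on irreducible projective varieties in any characteristic \cite[\S1.6]{Laz}. It remains true if one factor is a prime divisor: apply the theorem on the divisor, or on a resolution of it in the K\"ahler case. A product of K\"ahler classes is nondegenerate (see \cite{DN} and \cite[\S4]{Kle}).

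\begin{lem}\label{lorentz}
Let $Q$ be Lorentzian. For $Q(a,a)>0$, put
\[
\|x\|_{Q,a}^2=\frac{2Q(x,a)^2}{Q(a,a)}-Q(x,x).
\]
\begin{enumerate}
\item This defines a Euclidean seminorm with kernel $\ker Q$. It satisfies $|Q(x,y)|\leq\|x\|_{Q,a}\|y\|_{Q,a}$ and $\|a\|_{Q,a}^2=Q(a,a)$.
\item If $Q(a',a')>0$, then $\|x\|^2_{Q,a'}\leq\Big(1+\dfrac{4Q(a,a')^2}{Q(a,a)Q(a',a')}\Big)\|x\|^2_{Q,a}$.
\item If $Q(x,x),Q(y,y)\geq0$, then $Q(x,y)Q(a,a)\leq2|Q(x,a)Q(y,a)|$.
\item Suppose that $Q(x,x)\geq0$ and $Q(x,y)=0$. If $Q(y,y)>0$, then $x\in\ker Q$. If $Q(y,y)=0$ and $y\notin\ker Q$, then $x\in\R y+\ker Q$.
\end{enumerate}
\end{lem}

\begin{proof}
The form $Q$ is negative semidefinite on $a^\perp$, and $\|\cdot\|^2_{Q,a}$ is obtained by reversing its sign there. This gives (1). Parts (2) and (3) follow from (1) and the bound $\|y\|^2_{Q,a}\leq2Q(y,a)^2/Q(a,a)$, valid when $Q(y,y)\geq0$. In (4), $Q$ is negative semidefinite on $y^\perp$, with radical $\ker Q$ in the first case and $\R y+\ker Q$ in the second.
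\end{proof}

\subsection{Positivity}
In this subsection $X$ is compact K\"ahler. If $P$ is movable, $T$ is pseudo-effective and $\Theta$ is a product of $n-2$ nef classes, then $\Theta PT\geq0$. If $T$ is nef on a modification $\mu$, then $T\leq\mu^*\mu_*T$.

By the divisorial Zariski decomposition \cite{Bou04}, a pseudo-effective class is the sum of a movable class of the same volume and an effective $\R$-divisor, its negative part. If $P$ is movable and $E$ is effective, the negative part of $P+E$ is at most $E$, coefficientwise. The volume is continuous and vanishes outside the big cone \cite{Bou02}.

Popovici \cite{Pop} proved that $\alpha-P$ is big if $\alpha,P$ are nef and $\alpha^n>n\alpha^{n-1}P$. Applying this on modifications and taking limits gives
\begin{equation}\label{siu}
P\leq n\,\frac{\alpha^{n-1}P}{\alpha^n}\,\alpha\qquad(\alpha\text{ K\"ahler},\ P\text{ movable}).
\end{equation}

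Let $\xi$ be big. Resolving a K\"ahler current in $\xi$ with analytic singularities gives a decomposition $\mu^*\xi=P+E$, with $P$ nef and $E$ effective. We call it an \emph{approximation} of $\xi$, and identify it with its pull-backs to higher models. Ordered by decreasing $E$, the approximations form a directed set. Along it, $P^n\to\vol(\xi)$, and $\mu_*(P^{n-1})$ tends to the positive product $\langle\xi^{n-1}\rangle$ \cite[\S3]{BDPP}.

\begin{thrm}[\cite{Tos,WN,Vu}]\label{diff}
\leavevmode
\begin{enumerate}
\item The volume is $C^1$ on the big cone, with differential $n\langle\xi^{n-1}\rangle$ at $\xi$.
\item If $D$ is a smooth prime divisor with strict transform $\widetilde D$, then $P^{n-1}\widetilde D\to\langle\xi^{n-1}\rangle D$ along the approximations of $\xi$.
\end{enumerate}
\end{thrm}

Part (1) is \cite[Corollary 1.2]{Tos}. In (2), suppose first that $D$ is not contained in the non-K\"ahler locus of $\xi$. The limit is then the restricted volume, which is $1/n$ times the derivative of the volume along $D$ by \cite[Theorem C]{WN}. For the other $D$ this derivative vanishes \cite{Vu}, and (2) follows from $0\leq P^{n-1}\widetilde D\leq P^{n-1}\mu^*D$.

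\begin{lem}\label{approx}
Let $\xi$ be big, let $\pi:X_1\to X$ be a modification, and let $B$ be an effective $\R$-divisor on $X_1$ with smooth components. For an approximation $\nu^*\pi^*\xi=P+E$ of $\pi^*\xi$, put $\mu=\pi\circ\nu$ and let $F$ be the $\mu$-exceptional part of $\nu^*B$. Then
\[
P^n\to\vol(\xi),\qquad \mu_*(P^{n-1})\to\langle\xi^{n-1}\rangle,\qquad P^{n-1}F\to0.
\]
\end{lem}

\begin{proof}
If $D$ is $\pi$-exceptional, then $\vol(\pi^*x+sD)=\vol(x)$ for $s\geq0$. Differentiating gives $\pi_*\langle(\pi^*\xi)^{n-1}\rangle=\langle\xi^{n-1}\rangle$ and $\langle(\pi^*\xi)^{n-1}\rangle D=0$. This proves the first two limits, and shows that $P^{n-1}\nu^*D\to0$. For the other components $D$ of $B$, Theorem \ref{diff}(2) gives $P^{n-1}(\nu^*D-\widetilde D)\to0$.
\end{proof}

\section{Basics on collections of nef classes}\label{sec collec}

We use the non-vanishing criterion of Hu and Xiao (\cite{HX0}; see \cite[\S3.3]{HX1} for a version valid in any characteristic). It says that a product of at most $n$ nef classes is nonzero if and only if the sum of any $k$ of its factors has numerical dimension at least $k$.

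In this section $\LL\neq0$. Call a nonempty set $I\subset[m]$ \emph{tight} if $\nd(L_I)\leq|I|+1$. Let $M$ be as in Theorem \ref{A}, and let $\KK$ be the collection obtained from $\LL$ by replacing $L_i$ with $\omega$ for each $i\notin M$. Thus $\LL$ is critical exactly when $M=\emptyset$, and supercritical exactly when no set is tight.

\begin{lem}\label{tight}
We have $\LL L_i=0$ if and only if $i\in M$. If $\beta=\sum_{i\in S}t_iL_i$ with $S\neq\emptyset$ and all $t_i>0$, then $\LL\beta^2=0$ if and only if $S$ is contained in a tight set.
\end{lem}

\begin{proof}
By the criterion, $\LL L_i=0$ means that $\nd(L_I+L_i)\leq|I|$ for some $I$. As $\LL$ is subcritical, this says that $i\in I$ and $\nd(L_I)=|I|$. Likewise, $\LL\beta^2=0$ means that $\nd(L_{I\cup S})\leq|I|+1$ for some $I$. In that case $I\cup S$ is tight. Conversely, any tight $I\supset S$ satisfies this inequality.
\end{proof}

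\begin{lem}\label{pairs}
Suppose that $X$ is K\"ahler, $I$ is tight, and $P\leq L_I$ is movable. There is a number $b_I(P)\geq0$, depending only on $P$ and $(L_i)_{i\in I}$, such that $\LL P=b_I(P)\,\LL L_I$. The pair $(P,b_I(P)L_I)$ is degenerate.
\end{lem}

\begin{proof}
If $\LL_IL_I=0$, then $0\leq\LL\omega P\leq\LL\omega L_I=0$, and we put $b_I(P)=0$. Otherwise let $r=m-|I|$. For K\"ahler classes $x_0,\dots,x_r$, consider the ratio
\[
\frac{\LL_I\,P\,x_0\cdots x_r}{\LL_I\,L_I\,x_0\cdots x_r}.
\]
The form $Q=\LL_Ix_1\cdots x_r$ satisfies $0\leq Q(P,L_I)\leq Q(L_I,L_I)=0$ and $Q(P,P)\geq0$. By Lemma \ref{lorentz}(4), the ratio does not depend on $x_0$. By symmetry it is a constant $b_I(P)$, and multilinearity gives $\LL P=b_I(P)\LL L_I$. Finally, $0\leq\LL PL_I\leq\LL L_I^2=0$.
\end{proof}

The next argument is taken from \cite[\S5.2]{HX1}.

\begin{lem}\label{replace}
Suppose that $\LL x=0$, and that $x^2\LL_M\Theta\geq0$ for every product $\Theta$ of $m-|M|$ nef classes. Then $\KK x=0$.
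\end{lem}

\begin{proof}
Take $i\notin M$, and let $Q$ be the product obtained from $\LL$ by replacing $L_i$ with $\omega$. Then $Q(x,L_i)=0$, $Q(x,x)\geq0$ and $Q(L_i,L_i)=\LL L_i\omega>0$. Hence $x\in\ker Q$. The replacement preserves the non-vanishing of $\LL L_j$ for $j\notin M$, so we can repeat it for all indices outside $M$.
\end{proof}

\begin{lem}\label{dominate}
Suppose that $X$ is K\"ahler and that a curve class $C$ vanishes on $\Vneg$. Then $\pm C\leq K\LL\omega$ for some $K>0$.
\end{lem}

\begin{proof}
The space $\Vneg$ is the kernel of the seminorm
\[
p(\gamma)=\inf\{\LL\omega(P+P'):\ P,P'\text{ movable},\ \gamma-P+P'\in\Veff\}.
\]
Hence $|C\gamma|$ is bounded by a multiple of $p(\gamma)$. By the Zariski decomposition, it suffices to bound $p(D)$ by a fixed multiple of $\LL\omega D$ for prime divisors $D$. Both numbers vanish if $D$ is null.

If there is no such bound, we find distinct prime divisors $D_k$ such that $x_k=D_k/p(D_k)$ satisfies $\LL\omega x_k\to0$. Passing to a subsequence, we may assume that $p(x_k-x_{k+1})\to0$. Then we can write
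\[
x_k+P_k'+E_k'=x_{k+1}+P_k+E_k=:y_k.
\]
Here $P_k,P_k'$ are movable with $\LL\omega(P_k+P_k')\to0$, and $E_k,E_k'$ are effective combinations of null divisors with no common component.

The negative part of $y_k$ is supported both on $D_k+E_k'$ and on $D_{k+1}+E_k$. So it is zero, and $y_k$ is movable. Since $x_k=y_k-P_k'-E_k'$, we obtain the contradiction
\[
1=p(x_k)\leq\LL\omega(y_k+P_k')=\LL\omega x_k+2\LL\omega P_k'\to0.\qedhere
\]
\end{proof}

\section{The local Hodge index inequality}\label{sec local}

\subsection{A quantitative form}
The local inequalities of \cite{SvH23,HX1} correct an element of the kernel by null divisors, and then apply the Hodge index theorem on each divisor. We correct an arbitrary class by solving a penalized minimization problem. The summation over divisors is the Bochner argument of \cite{SvH19}.

\begin{lem}\label{local}
Let $\Theta$ be a product of $n-3$ nef classes, and let $\alpha,N$ be nef classes with $N\leq\alpha$ and $\Theta N\alpha^2>0$. Write $\|\cdot\|=\|\cdot\|_{\Theta\alpha,\alpha}$ and $\|\cdot\|_*=\|\cdot\|_{\Theta N,\alpha}$.
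\begin{enumerate}
\item Suppose that all these classes are K\"ahler and that $\alpha=N+\sum_iT_i$. Here the sum is finite, and each $T_i$ is a nonzero nef class or a positive multiple of a prime divisor. Put $d_i=\Theta\alpha^2T_i$. For every $\gamma\in V$ and $\kappa>0$, there are real numbers $f_i$ with
\[
\kappa\sum_id_if_i^2\leq\|\gamma\|^2,\qquad \Big\|\gamma+\sum_if_iT_i\Big\|_*^2\leq(13+2\kappa)\|\gamma\|^2.
\]
\item If $\alpha-N$ is nef, then $\|\gamma\|_*^2\leq7\|\gamma\|^2$ for every $\gamma\in V$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $Q=\Theta\alpha$. Every nef class $T\leq\alpha$ satisfies $\|T\|^2\leq2Q(T,\alpha)$, so
\begin{equation}\label{nefbound}
Q(x,T)^2\leq2Q(T,\alpha)\|x\|^2.
\end{equation}
Taking $T=N$, we get for every $x\in V$
\begin{equation}\label{compare}
\|x\|_*^2=\frac{2Q(x,N)^2}{Q(N,\alpha)}-Q(x,x)+\Theta(\alpha-N)x^2\leq5\|x\|^2+\Theta(\alpha-N)x^2.
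\end{equation}

(1) Choose the $f_i$ to minimize $\|\gamma'\|^2+\kappa\sum d_if_i^2$, where $\gamma'=\gamma+\sum f_iT_i$. The minimum is at most $\|\gamma\|^2$, which gives the first inequality. With $s=Q(\gamma',\alpha)/Q(\alpha,\alpha)$, the equations for the minimum read
\[
Q(\gamma',T_i)=d_i(2s+\kappa f_i).
\]
The form $\Theta T_i$ is Lorentzian, so $\Theta T_i\gamma'^2\leq Q(\gamma',T_i)^2/d_i$. Also $\sum d_i\leq Q(\alpha,\alpha)$ and $s^2Q(\alpha,\alpha)\leq\|\gamma'\|^2\leq\|\gamma\|^2$. Therefore
\[
\Theta(\alpha-N)\gamma'^2\leq\sum_id_i(2s+\kappa f_i)^2\leq(8+2\kappa)\|\gamma\|^2.
\]
Now apply \eqref{compare} to $\gamma'$.

(2) By continuity we may assume that $N$, $T=\alpha-N$ and the factors of $\Theta$ are K\"ahler. Then $\Theta T\gamma^2\leq Q(\gamma,T)^2/Q(T,\alpha)\leq2\|\gamma\|^2$ by \eqref{nefbound}, and \eqref{compare} applies.
\end{proof}

\subsection{Powers of one K\"ahler class}
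For the rest of this section $X$ is compact K\"ahler. The next estimate was suggested by the stability inequalities for convex bodies in \cite{KM,SvH22}, which rest on Reilly's formula. The proof here is different.

\begin{thrm}\label{unmixed}
For every $\eta>0$ there is a constant $K_\eta$, depending only on $n$ and $\eta$, with the following property. Let $\alpha$ be a K\"ahler class, let $\lambda>0$, and let $C,\Gamma$ be curve classes with $\pm C\leq\Gamma\leq\lambda\alpha^{n-1}$. Then
\[
|q(C;\alpha)|\leq\eta\,\lambda\,(\Gamma\alpha)+K_\eta\,\sigma,\qquad \sigma=\sup_P\frac{(CP)^2}{\alpha^{n-1}P},
\]
where $P$ runs over the nonzero movable classes with $P\leq\alpha$.
\end{thrm}

\begin{proof}
By homogeneity we may assume that $\alpha^n=1$. Write $\|\cdot\|=\|\cdot\|_{\alpha^{n-2},\alpha}$. The letter $c$ denotes constants depending only on $n$, and $K(\rho)$ denotes constants depending only on $n$ and $\rho$.

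\medskip\noindent\textbf{Claim.} \emph{Let $0<\delta,\rho\leq1$. Suppose that $\lambda\Gamma\alpha\leq1$, and that $|CP|\leq\delta\alpha^{n-1}P$ for all movable $P$. Then $|C\gamma|\leq c\rho+K(\rho)\sqrt\delta$ whenever $\|\gamma\|=1$.}

\medskip
The claim implies the theorem. Choose $\rho$, and then $\delta$, so that the bound in the claim is at most $\sqrt\eta$. We may assume $C\neq0$, so that $s^2=\lambda\Gamma\alpha+n\sigma/\delta^2$ is positive. By \eqref{siu}, a movable class $P$ with $\alpha^{n-1}P=1/n$ satisfies $P\leq\alpha$, and hence $|CP|\leq s\delta/n$. So the claim applies to $(C/s,\Gamma/s,\lambda/s)$ and gives $(C\gamma)^2\leq\eta s^2\|\gamma\|^2$ for all $\gamma$.

Now let $\alpha^{n-2}x=C$, and take $\gamma=2(x\alpha^{n-1})\alpha-x$. Then $C\gamma=\|x\|^2=\|\gamma\|^2$. Thus $|q(C;\alpha)|\leq\|x\|^2\leq\eta s^2$, as required. It remains to prove the claim.

\medskip\noindent\emph{Step 1. We write $2C$ as a difference of positive products.}
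We follow the variational method of Lehmann and Xiao \cite{LX19}. Put $C_\pm=\alpha^{n-1}+\Gamma\pm C$, so that
\[
\alpha^{n-1}\leq C_\pm\leq\alpha^{n-1}+2\Gamma.
\]
Since $\Gamma\alpha\leq\min(\lambda,1/\lambda)\leq1$, we have $C_\pm\alpha\leq3$.

As $C_\pm$ is positive on nonzero pseudo-effective classes, the function $C_\pm\xi/\vol(\xi)^{1/n}$ attains its minimum on the big cone, at some $\xi_\pm$. This class is movable, because removing a nonzero negative part would decrease the function. Scale it so that $C_\pm\xi_\pm=\vol(\xi_\pm)=:v_\pm$. Theorem \ref{diff}(1) then gives $C_\pm=\langle\xi_\pm^{n-1}\rangle$.

Comparison with $\xi=\alpha$ shows that $v_\pm^{1-1/n}\leq3$. The Khovanskii--Teissier inequality gives $v_\pm\geq\alpha^{n-1}\xi_\pm\geq v_\pm^{1/n}$. Together with \eqref{siu}, this yields
\begin{equation}\label{xi}
1\leq v_\pm\leq9,\qquad \xi_\pm\leq9n\alpha,\qquad |C\xi_\pm|\leq9\delta.
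\end{equation}

\medskip\noindent\emph{Step 2. We pass to modifications.}
Put $b=1/(40n)$. The class $R=\alpha/2-b(\xi_++\xi_-)$ is big. Choose a modification $\pi:X_1\to X$ with
\[
\pi^*\xi_\pm=P^0_\pm+E^0_\pm,\qquad \pi^*R=R_0+E_R,
\]
where $P^0_\pm,R_0$ are K\"ahler, $E^0_\pm,E_R$ are effective $\mathbb Q$-divisors, and $B=E^0_++E^0_-+E_R$ has simple normal crossings.

Take a sequence of modifications $\nu:Y\to X_1$, with $\mu=\pi\circ\nu$, and approximations $\mu^*\xi_\pm=P_\pm+E_\pm$. We require that $E_\pm\leq\nu^*E^0_\pm$ coefficientwise, and that the limits of Lemma \ref{approx} hold for both signs. The index $k$ of the sequence is suppressed, and is always taken large. We have
\[
\mu^*\alpha=\tfrac12\mu^*\alpha+b(P_++P_-)+\sum_iT_i,
\]
where the $T_i$ are $\nu^*R_0$ and the components of $b(E_++E_-)+\nu^*E_R$, taken with their coefficients.

Choose a K\"ahler class $\omega_Y\leq\mu^*\alpha$ on $Y$. For $0<\theta<1$, put $H=\theta(P_++P_-+\omega_Y)$ and
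\[
\alpha'=\mu^*\alpha+H,\qquad N=\tfrac12\mu^*\alpha+b(P_++P_-)+H.
\]
These classes are K\"ahler, and $\alpha'=N+\sum T_i$.

We have $H\leq c\theta\mu^*\alpha$, and intersection numbers of nef classes are monotone for the order $\leq$. Write $\gamma$ as a difference of K\"ahler classes. It follows that $(\mu^*\gamma)^j\alpha'^{\,n-j}=\gamma^j\alpha^{n-j}+O(\theta)$ for $j\leq2$, uniformly in $k$. We fix $\theta$, independently of $k$, so that $\|\mu^*\gamma\|_{\alpha'^{\,n-2},\alpha'}\leq2$.

\medskip\noindent\emph{Step 3. We correct $\gamma$.}
Apply Lemma \ref{local}(1) on $Y$ successively with $\Theta=N^j\alpha'^{\,n-3-j}$ for $j=0,\dots,n-3$, each time to the class produced by the previous step. Use $\kappa_j=a_j/\rho^2$, where $a_0=4$ and $a_{j+1}=(13+2\kappa_j)a_j$. At every step,
\[
d_i\geq w_i:=\big(\tfrac12\mu^*\alpha+\theta P_++\theta P_-\big)^{n-1}T_i.
\]
Adding the corrections, we obtain $\gamma'=\mu^*\gamma+\sum f_iT_i$ with
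\begin{equation}\label{corrected}
\sum_iw_if_i^2\leq n^2\rho^2,\qquad \|\gamma'\|_{N^{n-2},\alpha'}\leq K(\rho).
\end{equation}

\medskip\noindent\emph{Step 4. We estimate the corrected class.}
The nef classes $\alpha',N,P_+,P_-$ have volume at least $2^{-n}$ and are at most $c\mu^*\alpha$. So all their intersection numbers lie between two positive constants depending only on $n$. By Lemma \ref{lorentz}(2), changing the base point among these classes changes the seminorms by bounded factors.

Put $Q_j=P_+^jP_-^{n-2-j}$. The classes $N-bP_\pm$ are nef. Thus \eqref{corrected} and repeated use of Lemma \ref{local}(2), with base point $N$, give $\|\gamma'\|_{Q_j,P_+}\leq K(\rho)$.

Let $e_j=P_+^jP_-^{n-j}$. Then $e_n\to v_+$, and
\[
e_1\leq P_-^{n-1}\mu^*\xi_+\longrightarrow C_-\xi_+=v_+-2C\xi_+.
\]
By \eqref{xi}, $e_1\leq(1+19\delta)e_n$ for large $k$. In the same way $e_{n-1}\leq(1+19\delta)e_0$. So the numbers $s_j=\log(e_{j+1}/e_j)$, which are non-increasing by \eqref{KT}, satisfy
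\[
s_1+\dots+s_{n-1}\geq-19\delta,\qquad s_0+\dots+s_{n-2}\leq19\delta.
\]
Hence $s_0-s_{n-1}\leq38\delta$, all $|s_j|\leq57\delta$, and $|e_{j+1}-e_j|\leq c\delta$.

For $\zeta=P_+-P_-$ we have $Q_j(\zeta,P_+)=e_{j+2}-e_{j+1}$ and $Q_j(\zeta,\zeta)=e_{j+2}-2e_{j+1}+e_j$. Thus $\|\zeta\|^2_{Q_j,P_+}\leq c\delta$, and
\begin{equation}\label{mainterm}
|\gamma'(P_+^{n-1}-P_-^{n-1})|=\Big|\sum_{j=0}^{n-2}Q_j(\gamma',\zeta)\Big|\leq K(\rho)\sqrt\delta.
\end{equation}

\medskip\noindent\emph{Step 5. We estimate the correction.}
Let $P$ be $P_+$ or $P_-$. Since $w_i\geq\theta^{n-1}P^{n-1}T_i$, we may omit the indices with $w_i=0$. By \eqref{corrected} and the Cauchy--Schwarz inequality,
\[
\Big|\sum_if_iP^{n-1}T_i\Big|^2\leq n^2\rho^2\sum_i\frac{(P^{n-1}T_i)^2}{w_i}.
\]
The $\mu$-exceptional divisors contribute at most $\theta^{1-n}P^{n-1}F$ to the last sum. This tends to zero by Lemma \ref{approx}.

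For the other $T_i$, put $S_i=\mu_*T_i$. For large $k$ we have $\mu_*(P^{n-1})\leq2(\alpha^{n-1}+\Gamma)$. Since $T_i\leq\mu^*S_i$, we get
\[
P^{n-1}T_i\leq2(\alpha^{n-1}+\Gamma)S_i,\qquad w_i\geq2^{1-n}\alpha^{n-1}S_i.
\]
As $\Gamma\leq\lambda\alpha^{n-1}$ and $\sum S_i\leq\alpha$, these terms contribute at most
\[
c\sum_i(\alpha^{n-1}+\lambda\Gamma)S_i\leq c(1+\lambda\Gamma\alpha)\leq2c.
\]
With \eqref{mainterm}, this gives $|\mu^*\gamma\,(P_+^{n-1}-P_-^{n-1})|\leq c\rho+K(\rho)\sqrt\delta$ for large $k$. The left side tends to $2|C\gamma|$, which proves the claim.
\end{proof}

\subsection{Mixed products}
We use the mixed Hodge--Riemann relation in bidegree $(2,2)$ \cite{DN}. Let $\Psi$ be a product of $n-4$ K\"ahler classes and let $G$ be K\"ahler. If $z\in H^{2,2}(X,\R)$ and $zG\Psi=0$, then $z^2\Psi\geq0$.

\begin{lem}\label{bisect}
For $n\geq4$ and K\"ahler classes $A,B$, we have
\[
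q(C;A,B,\Psi)\geq\tfrac12\,q\big(C;A,\tfrac{A+B}2,\Psi\big)+\tfrac12\,q\big(C;\tfrac{A+B}2,B,\Psi\big).
\]
\end{lem}

\begin{proof}
Put $G=A+B$. Define $\gamma,x,y$ by
\[
AB\Psi\gamma=C,\qquad G^2\Psi x=AG\Psi\gamma,\qquad y=\gamma-x.
\]
The class $z=Ay-Bx=A\gamma-Gx$ satisfies $zG\Psi=0$. Therefore
\begin{equation}\label{HR}
0\leq z^2\Psi=AG\Psi y^2+BG\Psi x^2-C\gamma.
\end{equation}
Let $BG\Psi x_1=C$. Both $BG^2\Psi x$ and $BG^2\Psi x_1$ equal $CG$. The Hodge index theorem gives $BG\Psi(x-x_1)^2\leq0$, that is,
\[
q(C;G,B,\Psi)\leq2Cx-BG\Psi x^2.
\]
Since $G^2\Psi y=BG\Psi\gamma$, the same argument gives $q(C;A,G,\Psi)\leq2Cy-AG\Psi y^2$. Adding these and using \eqref{HR}, we get
\[
q(C;A,G,\Psi)+q(C;G,B,\Psi)\leq C\gamma=q(C;A,B,\Psi).
\]
This is the assertion, because $q$ is homogeneous of degree $-1$ in each K\"ahler class.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
There is nothing to prove if $m=1$. Put $A_t=\sum t_iA_i$. For a simplex $S\subset\Delta$ with vertices $t^1,\dots,t^m$, put $q(S)=q(C;A_{t^1},\dots,A_{t^m})$. Consider partitions of $\Delta$ into simplices. By Lemma \ref{bisect}, the sum $\sum_S|S|\,q(S)$, where $|S|$ is the measure of $S$, does not increase when a simplex is bisected at the midpoint of an edge.

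If a simplex has diameter at most $d$, the new edges created by bisecting a longest edge have length at most $\sqrt3d/2$. So repeated bisection of longest edges makes the mesh tend to zero. The sums start at $q(C;A_1,\dots,A_m)$, and they converge to the integral by continuity of $q$.
\end{proof}

\section{The numerical characterization}\label{sec char}

\subsection{Algebraic case}
Let $X$ be a smooth projective variety over an algebraically closed field. Extending the field changes neither $N^1(X)$ nor the nef cone. It does not change $\Veff$ either: a null divisor over the larger field specializes to an effective divisor of the same class, all of whose components are null. So we may assume that the field is uncountable. Scale $\omega$ so that every $\omega-L_i$ is ample.

\begin{lem}\label{gap}
If $\LL$ is critical, there are only finitely many null divisors. There is $c_1>0$ such that $\LL\omega D\geq c_1\omega^{n-1}D$ for all other prime divisors $D$.
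\end{lem}

\begin{proof}
Otherwise there are distinct prime divisors $D_k$ such that $D_k/(\omega^{n-1}D_k)$ converges to a class $x$ with $\LL x=0$. For a product $\Theta$ of $n-2$ nef classes we have $D_kD_{k+1}\Theta\geq0$, and so $x^2\Theta\geq0$. Lemma \ref{replace} gives $\omega^{n-2}x=0$. This contradicts $\omega^{n-1}x=1$.
\end{proof}

\begin{lem}\label{surfaces}
Let $A_2,\dots,A_m$ be rational ample classes with every $\omega-A_i$ ample. Suppose that $c_0=L_1^3A_2\cdots A_m/(4\omega^n)$ is positive. There is a smooth threefold $Y=H_2\cap\dots\cap H_m$, with $H_i$ very ample of class $k_iA_i$, such that every prime divisor $S\subset Y$ satisfies one of the following:
\begin{enumerate}
\item $S=D\cap Y$ as sets, for a prime divisor $D\subset X$;
\item $L_1\omega S\geq c_0\,\omega^2S$.
\end{enumerate}
\end{lem}

\begin{proof}
Put $X_m=X$. We construct $X_j=X_{j+1}\cap H_{j+1}$ by descending induction and set $Y=X_1$. The integral subvarieties of codimension two in $X_{j+1}$ lie in countably many flat families, with integral fibres and irreducible quasi-projective bases. A family that does not dominate $X_{j+1}$ sweeps out an irreducible subvariety of codimension one or two. By Bertini's theorems, we can choose $H_{j+1}$ so that $X_j$ is smooth, contains none of these subvarieties, and meets those of codimension one in irreducible sets.

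For a prime divisor $S\subset X_j$, put
\[
r(S)=\frac{L_1\omega A_2\cdots A_jS}{\omega^2A_2\cdots A_jS}.
\]
Let $j<m$. If the family of $S$ does not dominate $X_{j+1}$, then $S=S'\cap H_{j+1}$ as sets, for a prime divisor $S'\subset X_{j+1}$. In that case $r(S)=r(S')$. Starting from $j=1$ and moving upwards, we therefore reach either alternative (1) or a dominating family. It remains to prove $r(S)\geq c_0$ in the second case.

Let $\mathcal H$ be a projective closure of the base of the family, of dimension $h\geq2$. Let $\mathcal U\subset X_{j+1}\times\mathcal H$ be the closure of the total space, and let $F$ be the pull-back to $\mathcal U$ of a very ample class on $\mathcal H$. The push-forwards of $F^h$ and $F^{h-2}$ to $X_{j+1}$ are numerically positive multiples of $[S]$ and $[X_{j+1}]$. On $\mathcal U$, omitting pull-backs, put
\[
[x,y,z]=xyz\,F^{h-2}\omega A_2\cdots A_j.
\]
With $L=L_1$, Lemma \ref{lorentz}(3) gives
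\begin{align*}
[F,F,\omega]\,[F,L,L]&\leq2\,[F,F,L]\,[F,L,\omega],\\
[F,L,\omega]\,[L,L,L]&\leq2\,[F,L,L]\,[L,L,\omega].
\end{align*}
Perturb the three classes to ample ones, multiply these inequalities, cancel, and pass to the limit. We obtain a reverse Khovanskii--Teissier inequality (compare \cite{LX17}):
\[
[F,F,\omega]\,[L,L,L]\leq4\,[F,F,L]\,[L,L,\omega].
\]
Let $\Pi$ be the product of the $A_i$ with $i\neq j+1$. Then
\[
r(S)=\frac{[F,F,L]}{[F,F,\omega]}\geq\frac{L_1^3\omega\Pi}{4L_1^2\omega^2\Pi}\geq c_0.\qedhere
\]
\end{proof}

\begin{thrm}\label{step}
Let $\LL$ be critical with $\LL L_1^2>0$, and put $\Theta=L_2\cdots L_m$. Then $\ker\LL\subset\Veff+\ker(\omega\Theta)$.
\end{thrm}

\begin{proof}
Let $\gamma\in\ker\LL$. For small $\ep>0$, choose rational classes $A_i=L_i+\ep\omega+O(\ep^n)$ for $i\geq2$. Then
\[
\Theta_A:=A_2\cdots A_m=\sum_k\ep^k\Theta_k+O(\ep^n),\qquad \Theta_k=\sum_{|J|=k}\omega^k\prod_{i\geq2,\ i\notin J}L_i,
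\]
where $J\subset\{2,\dots,m\}$. For a null divisor $D$, let $k(D)$ be the least $k$ with $\omega^2D\Theta_k>0$. Let $W$ be the span of the finitely many curve classes $\omega D\Theta_{k(D)}$.

\medskip\noindent\emph{Step 1. We show that $\gamma\omega\Theta\in W$.}
Fix $0<\delta<1$ and put $\alpha=L_1+\delta\omega$. Take $\ep$ small in terms of $\delta$, and let $Y$ be given by Lemma \ref{surfaces}. We divide all intersection numbers on $Y$ by $k_2\cdots k_m$. The constants $c,K>0$ below depend on neither $\delta$ nor $\ep$.

Put $b=\LL L_1^2/(13\omega^n)$. Then $\alpha^3\Theta_A>3b\,\alpha^2\omega\Theta_A$. By Siu's criterion \cite[Theorem 2.2.15]{Laz}, whose proof is valid in any characteristic, $\alpha-b\omega$ is big on $Y$. Hence $\alpha|_Y=b\omega|_Y+\sum T_i$, where the $T_i$ are positive multiples of prime divisors of $Y$. The numbers $u_i=\omega^2T_i$ have sum at most $K$.

As $\ep\to0$, we have $\gamma^2\alpha\Theta_A\to\delta\gamma^2\omega\Theta$ and $\gamma\alpha^2\Theta_A\to\delta^2\gamma\omega^2\Theta$. Also $\alpha^3\Theta_A\geq\LL L_1^2$. Thus $\|\gamma|_Y\|^2_{\alpha,\alpha}\leq K\delta$. Lemma \ref{local}(1), with $N=b\omega$ and $\kappa=\delta^{-1/2}$, gives $\gamma'=\gamma|_Y+\sum f_iT_i$ with
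\[
\sum_i(\alpha^2T_i)f_i^2\leq K\delta^{3/2},\qquad \|\gamma'\|_*\leq K\delta^{1/4}.
\]
The members of a fixed basis of $N^1(X)$ have bounded seminorm $\|\cdot\|_*$ on $Y$. So, as curve classes on $X$,
\begin{equation}\label{curves}
\gamma\omega\Theta_A+\sum_if_i\,\omega T_i=O(\delta^{1/4}).
\end{equation}

Call $T_i$ \emph{special} if its support is $D\cap Y$ for a null divisor $D$. For the other $T_i$, Lemmas \ref{gap} and \ref{surfaces} give $L_1\omega T_i\geq cu_i$, and hence $\alpha^2T_i\geq c\delta u_i$. By Cauchy--Schwarz, the sum of $|f_i|u_i$ over these indices is at most $K\delta^{1/4}$. So they can be dropped from \eqref{curves}.

For special $T_i$ we have $\alpha^2T_i\geq\delta^2u_i$, so $|f_i|u_i\leq K\delta^{-1/4}$. This bound is independent of $\ep$. Moreover $\omega T_i/u_i=\omega D\Theta_A/(\omega^2D\Theta_A)$ converges to an element of $W$ as $\ep\to0$. Hence $\gamma\omega\Theta$ is within $K\delta^{1/4}$ of $W$. Letting $\delta\to0$ completes the step.

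\medskip\noindent\emph{Step 2. We remove the terms of positive order.}
By Step 1,
\[
\gamma\omega\Theta_0=\sum_kE_k\,\omega\Theta_k,
\]
where $E_k$ is a combination of null divisors with $k(D)=k$. Suppose that the last nonzero term has index $k\geq1$. The product of $E_k$ with any term of $\Theta_l$, $l<k$, vanishes against all pairs of divisor classes. Intersecting the identity with $E_k$ therefore gives $E_k^2\omega\Theta_k=0$.

Let $Q_J$ be the term of $\omega\Theta_k$ indexed by $J$, and pick $j\in J$. Then $Q_J(E_k,L_j)=0$, since this is $E_k\omega^2$ times a term of $\Theta_{k-1}$. Also $Q_J(L_j,L_j)\geq\LL L_j\omega>0$. Thus every $Q_J(E_k,E_k)$ is at most zero. Their sum vanishes, so $E_k\in\ker Q_J$ for every $J$. This contradicts $E_k\omega\Theta_k\neq0$. Hence $(\gamma-E_0)\omega\Theta=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
If $\LL$ is supercritical, Theorem \ref{step} applies to any index, by Lemma \ref{tight}. The collection $(\omega,L_2,\dots,L_m)$ is again supercritical, and its null divisors are null for $\LL$. Replacing the classes by $\omega$ one at a time, we get $\ker\LL\subset\Veff+\ker(\omega^{n-2})=\Veff$. The reverse inclusion is clear.
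\end{proof}

\subsection{K\"ahler case}
Let $X$ be compact K\"ahler, and write $\LL_\ep$ for the collection $(L_i+\ep\omega)_{i\in[m]}$.

\begin{prop}\label{growth}
Let $\LL\neq0$, and let $C$ be a curve class such that
\begin{enumerate}
\item[(a)] $\pm C\leq K\LL\omega$ for some $K$;
\item[(b)] $CP=b_I(P)\,CL_I$ for every tight set $I$ and every movable $P\leq L_I$.
\end{enumerate}
Then $\liminf_{\ep\to0}\ep\,q(C;\LL_\ep)\geq0$.
\end{prop}

\begin{proof}
We use induction on the number of tight sets. Let $J$ be their union.

\medskip\noindent\emph{Case 1: $J$ is nonempty and not tight.}
By Lemma \ref{tight}, $\LL L_J^2>0$, while $\LL L_i^2=0$ for $i\in J$. So $\LL L_iL_j>0$ for two distinct indices $i,j\in J$. Let $\LL'$ and $\LL''$ be obtained from $\LL$ by putting $(L_i+L_j)/2$ in place of $L_j$ and of $L_i$, respectively.

Since $\LL'(L_i+L_j)^2>0$, no tight set of $\LL'$ contains $j$. Thus every tight set of $\LL'$ is a tight set of $\LL$ indexing the same classes, and $\LL'$ has fewer tight sets than $\LL$. In particular (b) holds for $\LL'$. So does (a), because $\LL\omega\leq2\LL'\omega$. The same is true for $\LL''$. Lemma \ref{bisect} gives
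\[
q(C;\LL_\ep)\geq\tfrac12q(C;\LL'_\ep)+\tfrac12q(C;\LL''_\ep),
\]
and we conclude by induction.

\medskip\noindent\emph{Case 2: $J$ is empty or tight.}
By (a), there is $s\in\R$ with $CL_J=s\,\LL\omega L_J$. Put $C_\ep=C-s\LL_\ep\omega$ for $\ep\geq0$. By (b) and Lemma \ref{pairs},
\begin{equation}\label{vanish}
C_0P=0\quad\text{for every movable }P\leq L_J.
\end{equation}
Also $\pm C_\ep\leq\Gamma_\ep:=K'\LL_\ep\omega$, where $K'=K+|s|$. Finally,
\[
q(C;\LL_\ep)=q(C_\ep;\LL_\ep)+2s\,C_\ep\omega+s^2\LL_\ep\omega^2=q(C_\ep;\LL_\ep)+O(1).
\]
For $t\in\Delta$ and $0<\ep\leq1$, put
\[
\alpha=\sum_it_iL_i+\ep\omega,\qquad \tau=t_1\cdots t_m,\qquad g(t,\ep)=|q(C_\ep;\alpha)|.
\]
By Theorem \ref{D}, it suffices to prove that $\int_\Delta g\,dt=o(1/\ep)$. We first show that
\begin{equation}\label{uniform}
\max_{t\in\Delta}\ \ep\,\tau\,g(t,\ep)\longrightarrow0\qquad(\ep\to0).
\end{equation}

Expanding $\alpha^{n-2}$ gives $\alpha^{n-1}\geq\tau\LL_\ep\alpha\geq\ep\tau\LL_\ep\omega$. For $\tau>0$ we can therefore apply Theorem \ref{unmixed} with $\Gamma=\Gamma_\ep$ and $\lambda=K'/(\ep\tau)$. We obtain
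\[
\ep\tau g\leq\eta K'\,\Gamma_\ep\alpha+K_\eta\sup_P\frac{\ep\,(C_\ep P)^2}{\LL_\ep\alpha P},
\]
where $P$ runs over the nonzero movable classes with $P\leq\alpha$. The numbers $\Gamma_\ep\alpha$ are bounded and $\eta$ is arbitrary. So we need to show that the last quotient tends to zero along every sequence $(\ep,t,P)$ with $\ep\to0$.

By compactness we may assume that $t\to t^0$ and $P\to P_0$. Then $P_0$ is movable, and $P_0\leq\alpha_0:=\sum t_i^0L_i$. If $\LL\alpha_0P_0>0$, the quotient is $O(\ep)$.

Suppose that $\LL\alpha_0P_0=0$. Since $\ep|C_\ep P|\leq K'\LL_\ep\alpha P$, the quotient is at most $K'|C_\ep P|$. So it suffices to check that $C_0P_0=0$. If $\LL\alpha_0^2>0$, then $\LL P_0=0$ by Lemma \ref{lorentz}(4), and $C_0P_0=0$ by (a). If $\LL\alpha_0^2=0$, then $t^0$ is supported in $J$ by Lemma \ref{tight}. In that case $P_0\leq L_J$, and \eqref{vanish} applies. This proves \eqref{uniform}.

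The function $g$ is the absolute value of a rational function with no poles on $\Delta\times(0,1]$. So both $\max_tg$ and the left side of \eqref{uniform} are semialgebraic functions of $\ep$. Near $0$, such a function is either zero or asymptotic to a constant times a power of $\ep$ (see \cite[\S2.6]{BCR}). Hence there are $a,r>0$ with
\[
\tau g\leq\ep^{a-1},\qquad g\leq\ep^{-r}
\]
for all $t$ and all small $\ep$. For $0<\theta<1$ it follows that
\[
\int_\Delta g\,dt\leq\ep^{(a-1)(1-\theta)-r\theta}\int_\Delta\tau^{\theta-1}\,dt.
\]
The last integral is finite, and the exponent of $\ep$ exceeds $-1$ when $\theta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
If $\LL=0$, every class is negligible. So assume $\LL\neq0$.

For movable $P$, the norm of the curve class $\LL P$ is bounded by a multiple of $\LL\omega P$. Hence $\Vneg\subset\ker\LL$. For a degenerate pair of movable classes,
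\begin{equation}\label{pairker}
\|P-P'\|^2_{\LL,\omega}=-\LL P^2-\LL P'^2\leq0.
\end{equation}
Hence $\Vmov\subset\ker\LL$.

Let $U$ be the span of $\Vneg$ and the classes $P-b_I(P)L_I$ of Lemma \ref{pairs}. For the main formula and (1), we must show that $\ker\LL\subset U$. Let $\gamma\in\ker\LL$, and let $C$ be a curve class vanishing on $U$. By Lemma \ref{dominate}, Proposition \ref{growth} applies to $C$. Define $x_\ep$ by $\LL_\ep x_\ep=C$. Since $\LL_\ep\omega^2\geq\LL\omega^2>0$,
\[
\|x_\ep\|^2_{\LL_\ep,\omega}=\frac{2(C\omega)^2}{\LL_\ep\omega^2}-q(C;\LL_\ep)=o(1/\ep),\qquad \|\gamma\|^2_{\LL_\ep,\omega}=O(\ep).
\]
By Lemma \ref{lorentz}(1), $C\gamma=\LL_\ep x_\ep\gamma\to0$. So $C\gamma=0$ for all such $C$, and $\gamma\in U$.

We turn to (2). The tight sets of $\KK$ are contained in $M$, and $\KK L_i=0$ for $i\in M$. Applying (1) to $\KK$, we see that every class in $\ker\KK$ is negligible for $\KK$. If $\Theta$ is a product of $m-|M|$ nef classes, then $\LL_M\Theta\omega$ is at most a multiple of $\KK\omega$. So such a class is also negligible for $\LL_M\Theta$. It follows that $\ker\KK\subset\Vneg$, and that all the forms $\LL_M\Theta$ descend to $V/\ker\KK$.

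Next, there is a constant $K$ such that $\|P\|_{\KK,\omega}\leq K\LL\omega P$ for all movable $P$. Otherwise a sequence of movable classes of seminorm one would converge modulo $\ker\KK$ to a class $x$ satisfying the hypotheses of Lemma \ref{replace}. That lemma would give $\|x\|_{\KK,\omega}=0$, a contradiction. Hence every negligible class lies in the closure of the subspace $\Veff+\ker\KK$, and so in that subspace. This proves (2).

For a critical collection, $\KK=\omega^{n-2}$ has no kernel.
\end{proof}

\subsection{Application}
\begin{proof}[Proof of Corollary \ref{B}]
Suppose that $\ker\LL=0$. Then $\LL\neq0$, and $M=\emptyset$ by Lemma \ref{tight}. This gives (1). Condition (2) is clear, and (3) follows from Lemma \ref{pairs}. Conversely, (1) and (2) give $\Vneg=0$. By (1) and (3), every class $P-b_I(P)L_I$ is zero. So $\ker\LL=0$ by Theorem \ref{A}.

If $\LL AB>0$ and equality holds in \eqref{KT}, then $\LL B^2>0$. Put $c=\LL AB/\LL B^2$. The class $A-cB$ is isotropic and orthogonal to $B$, so it lies in $\ker\LL$ by Lemma \ref{lorentz}(4). Conversely, $A-cB\in\ker\LL$ implies equality. Theorem \ref{A} now gives the last assertion.
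\end{proof}

\section{Examples and further discussions}\label{sec ex}

The following example shows that $\Vneg$ cannot be replaced by $\Veff$ in Theorem \ref{A}, even if one adds $\Vdeg$.

\begin{exmple}\label{example}
Let $E_0$ be an elliptic curve. The symmetric group $S_3$ acts on the abelian surface $T=\{(x,y,z)\in E_0^3:x+y+z=0\}$, irreducibly on $H^{1,0}(T)$. Let $B\to B_0$ be a connected \'etale $S_3$-cover of a curve of genus two. Put $X=(B\times T)/S_3$, and let $\LL=(L)$, where $L$ is the class of a fibre of $X\to B_0$. The K\"unneth formula gives
\[
H^{1,1}(X,\R)=\R L\oplus\R\theta\oplus W.
\]
Here $\theta$ comes from the invariant polarization of $T$, and $W$ consists of the invariant real $(1,1)$-classes in $H^1(B)\otimes H^1(T)$. By the Chevalley--Weil formula, $H^{1,0}(B)$ contains the regular representation, so $W\neq0$.

We have $\ker\LL=\R L\oplus W$. The null divisors are the fibres, so $\Veff=\R L$. The Hodge index theorem for $\theta+L$ gives $\theta w^2<0$ for $0\neq w\in W$. Hence the movable classes in $\ker\LL$ are multiples of $L$. By \eqref{pairker}, both members of a degenerate pair of movable classes have $\theta$-coefficient zero. Thus $\Vmov\subset\R L$.

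We show that also $\Vdeg\subset\R L$. Let $(\alpha,\beta)$ be a degenerate pair of nef classes on a modification $\mu$. As in \eqref{pairker}, we have $\mu^*L\cdot(\alpha-\beta)=0$ and $\mu^*L\cdot\alpha^2=0$. If $\mu^*L\cdot\alpha=0$, then $\mu_*\alpha$ and $\mu_*\beta$ are movable classes in $\ker\LL$, and we are done.

Suppose that $\mu^*L\cdot\alpha\neq0$. Then $\alpha$ is nef and nonzero on a general fibre, where $\mu^*\theta$ is big. So the $\theta$-coefficient $s$ of $\mu_*\alpha$ is positive. Write
\[
\alpha-\beta=\mu^*(aL+w)+E,
\]
with $w\in W$ and $E$ exceptional. On a general fibre, $E$ restricts to an exceptional divisor of square zero, hence to zero. So the components of $E$ lie over points of $B_0$. Since $w$ vanishes on the fibres of $X$, we get $\mu^*w\cdot E=0$.

Apply Lemma \ref{lorentz}(4) to the form defined by $\alpha$, with $y=\mu^*L$ and $x=\alpha,\beta$. It shows that $\alpha(\alpha-\beta)$ is a multiple of $\alpha\,\mu^*L$. Intersecting with $\mu^*w$, we find
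\[
0=\alpha(\alpha-\beta)\mu^*w=\mu_*\alpha\cdot w^2=s\,\theta w^2.
\]
Hence $w=0$. Thus $\Veff+\Vmov+\Vdeg=\R L\neq\ker\LL$.

On the other hand, for $w\in W$ and $\delta>0$, the classes $w+\delta\theta+KL$ and $\delta\theta+KL$ are K\"ahler when $K$ is large. This shows directly that $w$ is negligible.
\end{exmple}

Two questions remain open. First, does Conjecture \ref{conj an} hold as stated for critical collections? By Theorem \ref{A}, this is equivalent to asking that the classes $P-b_I(P)L_I$ lie in $\Veff+\Vdeg$.

Second, does Theorem \ref{A} hold on $N^1(X)$ in positive characteristic for collections that are not supercritical? Our proof of Lemma \ref{bisect} uses the Hodge--Riemann relation in codimension two, which is not known in that setting.

\begin{thebibliography}{BDPP13}

\bibitem[BCR98]{BCR} J.~Bochnak, M.~Coste and M.-F.~Roy, \emph{Real algebraic geometry}, Springer, 1998.

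\bibitem[Bou02]{Bou02} S.~Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. \textbf{13} (2002).

\bibitem[Bou04]{Bou04} S.~Boucksom, \emph{Divisorial Zariski decompositions on compact complex manifolds}, Ann. Sci. \'Ecole Norm. Sup. \textbf{37} (2004).

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P.~Demailly, M.~P\u{a}un and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013).

\bibitem[DN06]{DN} T.-C.~Dinh and V.-A.~Nguy\^en, \emph{The mixed Hodge--Riemann bilinear relations for compact K\"ahler manifolds}, Geom. Funct. Anal. \textbf{16} (2006).

\bibitem[Hu26]{Hu} J.~Hu, \emph{On the kernels of Lefschetz operators}, arXiv:2610.12091.

\bibitem[HX22]{HX0} J.~Hu and J.~Xiao, \emph{Hard Lefschetz properties, complete intersections and numerical dimensions}, arXiv:2212.13548.

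\bibitem[HX23]{HX1} J.~Hu and J.~Xiao, \emph{Numerical characterization of the hard Lefschetz classes of dimension two, I: supercritical collections under certain rearrangement}, arXiv preprint, September 2023.

\bibitem[HX25]{HX2} J.~Hu and J.~Xiao, \emph{Numerical characterization of the hard Lefschetz classes of dimension two, II: supercritical collections of free divisor classes}, preprint, 2025.

\bibitem[Kle71]{Kle} S.~Kleiman, \emph{Les th\'eor\`emes de finitude pour le foncteur de Picard}, SGA 6, Expos\'e XIII, Lecture Notes in Math. 225, Springer, 1971.

\bibitem[KM22]{KM} A.~Kolesnikov and E.~Milman, \emph{Local $L^p$-Brunn--Minkowski inequalities for $p<1$}, Mem. Amer. Math. Soc. \textbf{277} (2022).

\bibitem[Laz04]{Laz} R.~Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem[LX17]{LX17} B.~Lehmann and J.~Xiao, \emph{Correspondences between convex geometry and complex geometry}, \'Epijournal G\'eom. Alg\'ebrique \textbf{1} (2017).

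\bibitem[LX19]{LX19} B.~Lehmann and J.~Xiao, \emph{Positivity functions for curves on algebraic varieties}, Algebra Number Theory \textbf{13} (2019).

\bibitem[Pan87]{Pan} A.~A.~Panov, \emph{On some properties of mixed discriminants}, Math. USSR-Sb. \textbf{56} (1987).

\bibitem[Pop16]{Pop} D.~Popovici, \emph{Sufficient bigness criterion for differences of two nef classes}, Math. Ann. \textbf{364} (2016).

\bibitem[SvH19]{SvH19} Y.~Shenfeld and R.~van Handel, \emph{Mixed volumes and the Bochner method}, Proc. Amer. Math. Soc. \textbf{147} (2019).

\bibitem[SvH22]{SvH22} Y.~Shenfeld and R.~van Handel, \emph{The extremals of Minkowski's quadratic inequality}, Duke Math. J. \textbf{171} (2022).

\bibitem[SvH23]{SvH23} Y.~Shenfeld and R.~van Handel, \emph{The extremals of the Alexandrov--Fenchel inequality for convex polytopes}, Acta Math. \textbf{231} (2023).

\bibitem[Tos26]{Tos} V.~Tosatti, \emph{Transcendental Morse inequality on K\"ahler manifolds}, arXiv:2608.30153.

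\bibitem[Vu23]{Vu} D.-V.~Vu, \emph{Derivative of volumes of big cohomology classes}, arXiv:2307.15909.

\bibitem[WN21]{WN} D.~Witt Nystr\"om, \emph{Deformations of K\"ahler manifolds to normal bundles and restricted volumes of big classes}, arXiv:2103.03660.

\bibitem[XZ26]{XZ} G.~Xiong and D.~Zou, \emph{The equality cases of the Aleksandrov--Fenchel inequality}, arXiv:2612.11359.

\end{thebibliography}

\end{document}
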